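\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[unicode]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\newtheorem{para}[thm]{\bf}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\rmG}{\mathrm{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Fl}{{\mathscr{F}\!\ell}}
\newcommand{\cO}{\mathcal{O}}
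\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Noncongruence ball quotients in $p$-adic towers]{Cohomology of noncongruence ball quotients in $p$-adic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an arithmetic lattice in $\SU(n-1,1)$, $n\geq 3$, defined by a noncommutative division algebra. We do not assume that $\Gamma$ is a congruence subgroup. We prove that its low degree cohomology with coefficients in $\Z[1/p]$ becomes constant along the congruence tower at any place above $p$ where the algebra ramifies. The range always includes degree one, and for $n$ prime it includes every degree except the middle one. This extends a theorem of Clozel, up to a bounded error, to all finite covers and to torsion coefficients. The proof is a stationary phase argument for $\ell$-adic sheaves, in which the phase is computed by the geometric Sen operator.
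\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{para}
Let $E$ be a CM field with maximal totally real subfield $F$. Let $B$ be a central simple $E$-algebra of degree $n\geq 3$, with an involution $*$ inducing complex conjugation on $E$, and let $\rmG_1$ be the $F$-group $\SU(B,*)$. We suppose that $\rmG_1$ is $\SU(n-1,1)$ at one real place $\tau_0$ and is compact at the others. An arithmetic subgroup $\Gamma\subseteq \rmG_1(F)$ then acts on the complex ball of dimension
\[d=n-1.\]
Up to commensurability, all arithmetic lattices in $\SU(n-1,1)$ arise in this way. We assume that $B\not\cong \Mat_n(E)$. These are the lattices of the \emph{second type}, and they are cocompact.

Their congruence subgroups have very little cohomology. If $n$ is prime and $\Gamma$ is a congruence subgroup, Clozel \cite{Clo93} proved that $\Gamma$ has the same Betti numbers as $\bP^d$ outside degree $d$. For $n=3$ this is due to Rogawski \cite{Rog90}. The proofs use the trace formula. They say nothing about torsion, and nothing about the other subgroups of finite index. In this paper we show that, up to a bounded error along a $p$-adic tower, neither restriction is needed.
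\end{para}

\begin{para} \label{defr}
The algebra $B$ ramifies above some finite place $v$ of $F$. Such a place splits in $E$, because $B$ carries the involution $*$. Fix one, and let $p$ be its residue characteristic. Then
\[\rmG_1(F_v)\cong \SL_m(D),\qquad n=me,\]
where $D$ is a central division algebra over $F_v$ of degree $e\geq 2$. Let $n_0$ be the least prime factor of $n$, and put
\[r=\begin{cases} e & \text{if } m\geq 2,\\ n-n/n_0 & \text{if } m=1.\end{cases}\]
We always have $r\geq 2$, and $r=d$ when $n$ is prime. For a compact open subgroup $U\subseteq \rmG_1(F_v)$ we write $\Gamma(U)=\Gamma\cap U$.
\end{para}

\begin{thm} \label{MT}
Let $\Gamma\subseteq \rmG_1(F)$ be any arithmetic subgroup. There is a compact open subgroup $U_*\subseteq \rmG_1(F_v)$ such that, for every open subgroup $U\subseteq U_*$ and every $\Z[1/p]$-module $A$, the restriction map
\[H^i(\Gamma(U_*),A)\longrightarrow H^i(\Gamma(U),A)\]
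is an isomorphism for $i<r$ and for $i>2d-r$.
\end{thm}

The same holds with coefficients in an arbitrary finite-dimensional complex representation of $\Gamma$ (Corollary \ref{coeff}). Theorem \ref{general} is a version for finite covers of any compact Shimura variety of Hodge type.

\begin{cor} \label{introcor}
Let $U$ run through the open subgroups of $U_*$.
\begin{enumerate}
\item The first Betti number of $\Gamma(U)$ is constant.
\item Suppose that $n$ is prime. Then the prime-to-$p$ torsion subgroup of $H^i(\Gamma(U),\Z)$ is independent of $U$ for every $i$. Over any field of characteristic different from $p$, the Betti numbers of $\Gamma(U)$ are constant outside degree $d$, and $b_d(\Gamma(U))-(-1)^d\chi(\Gamma(U))$ is constant.
\end{enumerate}
\end{cor}

The second part resembles Washington's theorem \cite{Was78} on the $\ell$-part of class numbers in a cyclotomic $\Z_p$-extension. Here a single $U_*$ works for all $\ell\neq p$.

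\begin{para}
For a general $\Gamma$, the earlier bounds on Betti numbers in such towers grow like a positive power of the index. See Sarnak--Xue \cite{SX91}, Calegari--Emerton \cite{CE09} and Bergeron--Linnell--L\"uck--Sauer \cite{BLLS14}. The vanishing theorem of Caraiani--Scholze \cite{CS17} does apply to $\ell$-torsion. It concerns the generic part for the Hecke action, and so needs congruence level.

We do not prove that the constant in Corollary \ref{introcor}(1) is zero. That would answer the virtual first Betti number question for these lattices (cf.\ \cite[\S 9]{Kap13}), which remains open. What is settled here is the question of growth along the tower.
\end{para}

\begin{para}
Let us describe the proof. The cohomology which first appears at a deep level is that of local systems $\cL_\sigma$, attached to deep representations $\sigma$ of a compact $p$-adic group. On a small subgroup, $\sigma$ is a sum of characters $g\mapsto\zeta^{\psi(\log g)}$, where $\psi$ is a linear form on the Lie algebra. We view the ball quotient as a $p$-adic analytic space and restrict $\cL_\sigma$ to a disc whose radius matches the depth of $\sigma$. There each character becomes the sheaf of roots of a function $\exp(\alpha z)$. Such a sheaf has no cohomology unless it is trivial, and we show that it is nontrivial when $\psi$ does not vanish on the geometric Sen operator. So only a neighbourhood of the zeros of $\psi$ contributes. Under the Hodge--Tate period map these zeros lie over the eigenlines of a nonzero element of $\mathfrak{sl}_m(D)$, and this element has small eigenspaces. Artin vanishing for affinoids finishes the argument. No Hecke operator is used, which is why an arbitrary finite cover is allowed.

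Geometric Sen theory is due to Pan \cite{Pan22} and Rodr\'iguez Camargo \cite{RCa,RCb}, who use it with $p$-adic coefficients. See also Lan--Pan \cite{LP26} for vanishing results in that setting. On curves, the link between Kummer covers of small discs and zeros of the Hodge--Tate differential was exploited by Lepage \cite{Lep13}. Bounding twisted cohomology by the zero locus of a one-form goes back to Green--Lazarsfeld \cite{GL87}.
\end{para}

Notation: $C$ is the completion of $\overline{\Q}_p$, and we fix a compatible system of $p$-power roots of unity in it. The absolute value of a matrix is the maximum of those of its entries. The letter $\ell$ denotes a prime different from $p$. A \emph{local system} is a local system of finite-dimensional $\Fbar_\ell$-vector spaces which becomes constant on a finite \'etale cover.

\section{Proof of the main theorem}

\subsection{Recollections on the Hodge--Tate period map}

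\begin{para} \label{setup}
Until \S\ref{ball} we work with a Shimura datum $(\rmG,\mathrm{X})$ of Hodge type such that $\rmG^{\mathrm{ad}}$ is anisotropic over $\Q$, and $d$ is the complex dimension of $\mathrm{X}$. A symplectic embedding gives $\rmG\subseteq\GL_N$. Fix an isomorphism $\bC\cong C$. Let $\Fl$ be the flag variety of $\rmG_C$ parametrizing Hodge--Tate filtrations. For a point $x$ of $\Fl$, let $\mathfrak{n}_x$ be the Lie algebra of the unipotent radical of its stabilizer.

Put $\mathfrak{g}=\Lie \rmG(\Q_p)\subseteq \Mat_N(\Q_p)$, and fix a decomposition into ideals $\mathfrak{g}=\mathfrak{h}\oplus\mathfrak{h}'$ with $\mathfrak{h}\neq 0$. We extend a $\Q_p$-linear form $\psi$ on $\mathfrak{h}$ by zero on $\mathfrak{h}'$ and on a fixed complement of $\mathfrak{g}$ in $\Mat_N(\Q_p)$. By linearity, $\psi$ can then be evaluated on matrices over any $\Q_p$-algebra. Define a closed subvariety of $\Fl$ and an integer by
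\[\Fl^\psi=\{x\in\Fl : \psi(\mathfrak{n}_x)=0\},\qquad b=\max_{\psi\neq 0}\dim\Fl^\psi.\]
It is important that the maximum is taken over $\Q_p$-rational forms only.
\end{para}

\begin{para}
Choose lattices $\mathfrak{u}\subseteq\mathfrak{h}$ and $\mathfrak{u}'\subseteq\mathfrak{h}'$ so small that $\mathfrak{k}=\mathfrak{u}\oplus\mathfrak{u}'$ satisfies $\mathfrak{k}\subseteq p^2\Mat_N(\Z_p)$ and $[\mathfrak{k},\mathfrak{k}]\subseteq p^2\mathfrak{k}$. For $k\geq 0$ we have torsion-free pro-$p$ groups
\[U_k=\exp(p^k\mathfrak{u}),\qquad K_k=\exp(p^k\mathfrak{k})=U_k\times\exp(p^k\mathfrak{u}').\]
They are normal in $K_0$, and $K_k$ acts trivially on $\mathfrak{k}/p^k\mathfrak{k}$. By the Campbell--Hausdorff formula, the logarithm gives isomorphisms of groups
\begin{equation} \label{BCH}
K_j/K_k\cong p^j\mathfrak{k}/p^k\mathfrak{k},\qquad U_j/U_k\cong p^j\mathfrak{u}/p^k\mathfrak{u}\qquad (j\leq k\leq 2j).
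\end{equation}

Fix a sufficiently small tame level $K^p$, and let $S_k$ be the Shimura variety of level $K^pK_k$. It is smooth and projective. Let
\[Y\longrightarrow S_0\]
be \emph{any} finite \'etale morphism, and put $Y_k=Y\times_{S_0}S_k$. We use the same letters for the associated adic spaces over $C$. By the comparison theorems \cite{Hub96}, this does not change the cohomology of local systems. The tower $(Y_k)$ is a $K_0$-torsor over $Y$. Hence a smooth finite-dimensional $\Fbar_\ell$-representation $\sigma$ of $U_k$ defines a local system $\cL_\sigma$ on $Y_k$, through the projection $K_k\to U_k$. The main work is to prove the following.
\end{para}

\begin{thm} \label{general}
There is an integer $k_1$ with the following property. For every $\ell\neq p$ and every smooth finite-dimensional $\Fbar_\ell$-representation $\sigma$ of $U_0$ with $\sigma^{U_{k_1}}=0$,
\[H^i(Y,\cL_\sigma)=0\qquad\text{if } |i-d|>b.\]
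\end{thm}

We need two results on the tower. The first is due to Scholze.

\begin{thm} \label{HT}
There are a perfectoid space $S_\infty\sim\varprojlim_k S_k$ and a Hodge--Tate period map $\pi:S_\infty\to\Fl$. There is also a morphism $\iota:\Fl\to\bP^q_C$ with the following property. Let $f$ be a nonzero linear form on $\bP^q_{\Fbar_p}$. Then the set of points of $S_\infty$ whose image under $\iota\circ\pi$ specializes into $\{f\neq 0\}$ is the preimage of an affinoid open subset of $S_k$, for all large $k$.
\end{thm}

\begin{proof}
The first sentence is \cite[Theorem IV.1.1]{Sch15} together with \cite[Theorem 2.1.3]{CS17}. Let $\iota$ be given by the Pl\"ucker coordinates $s_J$ used in the former theorem. That theorem also shows that the loci where one $|s_J|$ is maximal come from affinoids at finite level, and that on these loci the coordinates can be approximated at finite level. As in the proof of \cite[Theorem IV.3.1]{Sch15}, we can therefore apply \cite[Lemma II.1.1]{Sch15}. For large $k$ it gives a projective formal model of $S_k$, an ample line bundle $\mathfrak{L}$ on it, and sections $\bar{s}_J$ of $\mathfrak{L}/p$ which pull back to the $s_J$ modulo $p$. The locus where $f((\bar{s}_J)_J)\neq 0$ is an affine open formal subscheme. Its generic fibre is the required affinoid.
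\end{proof}

\begin{para}
A \emph{chart} is an affinoid open $W\subseteq S_0$ with a standard \'etale map $(T_1,\dots,T_d)$ to the torus $\{|T_1|=\dots=|T_d|=1\}$. Let $W_\infty\subseteq S_\infty$ be its preimage, and let $\widetilde{W}$ be obtained from $W_\infty$ by extracting all $p$-power roots of the $T_i$. This is a right torsor over $W$ under $K_0\times\Z_p^d$. The second result combines theorems of Liu--Zhu and Rodr\'iguez Camargo.
\end{para}

\begin{thm} \label{Sen}
The space $S_0$ is covered by finitely many charts $W$ with the following structure. There are commuting nilpotent matrices $\theta_1,\dots,\theta_d\in \Mat_N(\cO(W))$ and a matrix $M\in\GL_N(\widehat{\cO}(\widetilde{W}))$ such that
\begin{equation} \label{period}
M(\tilde{x}\cdot(g,\gamma))=g^{-1}\,M(\tilde{x})\,\exp\Big(\sum_i\gamma_i\theta_i(\tilde{x})\Big)
\end{equation}
for $(g,\gamma)\in K_0\times\Z_p^d$. The matrices $\Theta_i=M\theta_iM^{-1}$ are functions on $W_\infty$, and at every point $y$ they form a basis of $\mathfrak{n}_{\pi(y)}$.
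\end{thm}

\begin{proof}
The representation $\Q_p^N$ defines a $p$-adic \'etale sheaf $\mathbb{L}$ on a model of $S_0$ over a finite extension of $\Q_p$. By \cite[Theorem 2.1]{LZ17} there are a vector bundle $\mathcal{H}$ on $S_0$ with a nilpotent Higgs field, and an isomorphism $\mathcal{H}\otimes\cO\bC\cong\mathbb{L}\otimes\cO\bC$ respecting Higgs fields. Take charts defined over a finite extension of $\Q_p$ on which $\mathcal{H}$ is free.

Over $\widetilde{W}$, the period sheaf $\cO\bC$ is a polynomial ring $\widehat{\cO}[t_1,\dots,t_d]$, by \cite[\S 6]{Sch13a}. The group $\Z_p^d$ translates the variables, and the Higgs field acts by partial derivatives. So the matrix of the isomorphism has the form $M\exp(-\sum t_i\theta_i)$, where the $\theta_i$ are, up to sign, the components of the Higgs field of $\mathcal{H}$. Its equivariance is \eqref{period}.

The columns of $M$ are thus a basis of $\mathbb{L}\otimes\widehat{\cO}$ on which $\Z_p^d$ acts analytically, with derivatives $\theta_i$. Hence $\sum\Theta_i\,d\log T_i$ is the geometric Sen operator of \cite{RCa}. By \cite[Theorem 1.1.4]{RCb}, this operator identifies the pullback of the tangent bundle with the pullback under $\pi$ of the bundle $(\mathfrak{n}_x)_x$.
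\end{proof}

\begin{para} \label{etale}
We also use the following facts about local systems on an affinoid $V$ over a complete algebraically closed extension of $\Q_p$.
\begin{enumerate}
\item Their cohomology vanishes above degree $\dim V$. See \cite[Theorem 7.3]{BM21} and \cite[Corollary 3.2.3]{Hub96}.
\item Their cohomology can be computed on the Berkovich space \cite[\S 8.3]{Hub96}. It is unchanged by extension to a larger complete algebraically closed field \cite[Theorem 7.6.1]{Ber93}.
\item Let $\B$ be a closed disc and $\mathcal{F}$ a local system on $V\times\B$. The stalk of $R^i\pr_{1*}\mathcal{F}$ at a geometric point of the Berkovich space of $V$ is the cohomology of the fibre \cite[Theorem 5.3.1]{Ber93}. With constant coefficients, $\B$ has the cohomology of a point.
\end{enumerate}
\end{para}

\subsection{The case of a disc}

\begin{para}
Let $C'$ be a complete algebraically closed extension of $C$. For an integer $s$, let $\B(s)$ be the disc $|z|\leq|p|^s$ over $C'$. It is a group under addition. The bounds in this subsection do not depend on $C'$.
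\end{para}

\begin{lem} \label{Kummer}
Let $h\geq 1$, and let $\mathcal{T}$ be a $\Z/p^h$-torsor on $\B(s)$.
\begin{enumerate}
\item $\mathcal{T}$ is trivial on $\B(s+h+2)$.
\item If $2t\geq h+3$, then on $\B(s+t)$ it is the torsor of $p^h$-th roots of $\exp(\alpha z)$, for some $\alpha\in C'$ with $|\alpha|\leq|p|^{-s}$.
\end{enumerate}
\end{lem}

\begin{proof}
Line bundles on a closed disc are trivial. So $\mathcal{T}$ is the torsor of $p^h$-th roots of a unit $u=1+\sum_{i\geq 1}a_iz^i$, with $|a_i|<|p|^{-is}$. For $t\geq 2$ we have, on $\B(s+t)$,
\[u=\exp(\log u),\qquad |\log u|\leq|p|^t,\qquad |\log u-a_1z|\leq|p|^{2t-1}.\]
If $|w|\leq|p|^{h+2}$, then $\exp(w)$ has the $p^h$-th root $\exp(w/p^h)$. Both claims follow, with $\alpha=a_1$.
\end{proof}

\begin{lem} \label{acyclic}
Let $\cK$ be a rank one local system on a disc $\B=\B(s)$, obtained from the torsor of $p^h$-th roots of a convergent function $\exp(\alpha z)$. If $\cK$ is nontrivial, then $H^i(\B,\cK)=0$ for all $i$.
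\end{lem}

\begin{proof}
Let $\mu:\B\times\B\to\B$ be the addition. The functional equation of the exponential gives $\mu^*\cK\cong\pr_1^*\cK\otimes\pr_2^*\cK$. Put $H=H^i(\B,\cK)$. By \ref{etale}, the sheaf $R^i\pr_{1*}\pr_2^*\cK$ is constant with value $H$. Therefore $R^i\pr_{1*}\mu^*\cK\cong\cK\otimes H$.

On the other hand, $(\pr_1,\mu)$ is an automorphism of $\B\times\B$ over the first factor. So the same sheaf is constant with value $H$. Taking global sections gives $H\cong H^0(\B,\cK)\otimes H=0$.
\end{proof}

\begin{para} \label{Gauss}
Nontriviality will be tested at the Gauss point of $\B(s)$, for $s\geq 2$. Its field $L$ is the completion of $C'(z)$ for the Gauss norm with $|z|=|p|^s$. Let $\widehat{\overline{L}}$ be the completion of an algebraic closure, and $G_L=\Gal(\overline{L}/L)$. For $w\in L^\times$, let $\kappa_w:G_L\to\Z_p$ be its Kummer character.

We use Ax's lemma \cite{Ax70} in the following form. Let $L'\subseteq\overline{L}$ be an extension of $L$, and let $\delta>0$. If $y\in\widehat{\overline{L}}$ satisfies $|\tau y-y|\leq\delta$ for all $\tau$ fixing $L'$, then $|y-y'|\leq|p|^{-2}\delta$ for some $y'\in L'$.
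\end{para}

\begin{lem} \label{Tate}
For every $f\in L$ and $y\in\widehat{\overline{L}}$, there is $\tau\in G_L$ with
\[|f\kappa_{\exp z}(\tau)-(\tau y-y)|\geq|p|^{s+2}|f|.\]
\end{lem}

\begin{proof}
On a smooth affinoid over $C'$, there is a linear isomorphism from $\Omega^1$ to the pro-\'etale cohomology $H^1(\widehat{\cO}(1))$ which sends $d\log w$ to the Kummer class of $w$ \cite[Proposition 3.23, Lemma 3.24]{Sch13b}. Apply this to the annulus $|z|=|p|^s$, where $d\log(\exp z)=z\,d\log z$, and restrict to the Gauss point. We find that $\kappa_{\exp z}-z\kappa_z$ is a coboundary with values in $\widehat{\overline{L}}$.

We may assume $f\neq 0$. After changing $y$ and dividing by $fz$, it remains to find $\tau$ with $|\kappa_z(\tau)-(\tau y-y)|\geq|p|^2$. Suppose there is none. Since $G_L$ is compact, the left side is then bounded by some $\delta$ with $0<\delta<|p|^2$.

Put $u=z/p^s$, so that $\kappa_u=\kappa_z$. By Ax's lemma for $L'=L(u^{1/p^\infty})$, there are $h$ and $y'\in L(u^{1/p^h})$ with $|y-y'|<1$. Thus
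\[|\kappa_u(\tau)-(\tau y'-y')|<1\qquad\text{for all }\tau\in G_L.\]
The residue field of $L$ is the rational function field in the reduction of $u$. So the elements $u^{a/p^h}$, $0\leq a<p^h$, form an orthonormal basis of $L(u^{1/p^h})$ over $L$. They are eigenvectors of $G_L$, and the coefficient of $u^0$ in $\tau y'-y'$ is zero. Hence $|\kappa_u(\tau)|<1$ for all $\tau$. This says that $u$ is a $p$-th power in $L$, which is false.
\end{proof}

\subsection{Vanishing away from the critical locus}

\begin{para} \label{chars}
Fix an integer $k_0\geq 1$. For $k\geq 6k_0$ put $j=\lfloor 2k/3\rfloor$, so that $k_0\leq j\leq k+1\leq 2j$. Let $\zeta\in\Fbar_\ell$ be a primitive $p^{k+1}$-th root of unity. For $\psi\in\mathfrak{u}^*=\Hom(\mathfrak{u},\Z_p)$, set
\[\chi_\psi(g)=\zeta^{\psi(\log g)}\qquad (g\in U_j).\]
By \eqref{BCH}, these are exactly the characters of $U_j/U_{k+1}$. The order of $\chi_\psi$ divides $p^{k+1-j}$. It is nontrivial on $U_k$ if and only if $\psi$ is \emph{primitive}, that is, $\psi\notin p\mathfrak{u}^*$.

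Write $Y_\infty=Y\times_{S_0}S_\infty$. Let $V\subseteq Y_{k_0}$ be an affinoid open lying over one of the charts $W$ of Theorem \ref{Sen}, and let $V_\infty\subseteq Y_\infty$ be its preimage. Fix an index $i\in\{1,\dots,d\}$ and an integer $c\geq 0$.
\end{para}

\begin{prop} \label{phase}
There is an integer $k_1$, independent of $\ell$, with the following property. Let $k\geq k_1$, and let $\sigma$ be a finite-dimensional $\Fbar_\ell$-representation of $U_{k_0}/U_{k+1}$. Suppose that $\sigma|_{U_j}$ is a direct sum of characters $\chi_\psi$, with each $\psi$ satisfying
\begin{equation} \label{noncrit}
|\psi(\Theta_i)|\geq|p|^c\quad\text{on }V_\infty.
\end{equation}
Then $H^*(V,\cL_\sigma)=0$.
\end{prop}

\begin{para} \label{flow}
We will restrict $\cL_\sigma$ to the orbits of a flow. The derivation $\partial=T_i\,\partial/\partial T_i$ is a bounded operator on $\cO(V)$. So for some $s_0\geq 2$ the series $\exp(z\partial)$ converges for $|z|\leq|p|^{s_0}$. It defines an action of the additive disc over $C$,
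\[\Phi:V\times\B(s_0)\longrightarrow V,\]
which multiplies $T_i$ by $\exp z$ and fixes the other coordinates.

Let $x\in V(C')$, with $C'$ any complete algebraically closed extension of $C$. We get an orbit map $\Phi_x:\B(s_0)\to V$ from the disc over $C'$. Pull back the $K_{k_0}$-torsor $V_\infty\to V$ along $\Phi_x$. For $s\geq s_0$, let $\Pi_s\subseteq K_{k_0}$ be its monodromy group over $\B(s)$, computed at any chosen point of the torsor above the Gauss point of $\B(s)$. The next two lemmas bound $\Pi_s$ from above and from below. In both, the meaning of ``large'' is independent of $C'$, of $x$ and of the chosen point.
\end{para}

\begin{lem} \label{upper}
For large $s$ we have $\Pi_s\subseteq K_{\lceil 9s/10\rceil}$.
\end{lem}

\begin{proof}
Suppose that $\Pi_s\subseteq K_{a'}$ and $a'<a\leq 2a'$. By \eqref{BCH}, the group $K_{a'}/K_a$ is a product of copies of $\Z/p^{a-a'}$. Lemma \ref{Kummer}(1) then shows that $\Pi_{s+a-a'+2}\subseteq K_a$. Starting from $\Pi_{s_0}\subseteq K_{k_0}$, we reach any $a\geq k_0$ in at most $\lceil\log_2a\rceil$ such steps. Hence $\Pi_s\subseteq K_a$ whenever $s\geq s_0+a+2\lceil\log_2a\rceil$. For large $s$ this applies to $a=\lceil 9s/10\rceil$.
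\end{proof}

\begin{lem} \label{lower}
Let $s$ be large. For every $\psi\in\mathfrak{u}^*$ satisfying \eqref{noncrit}, there is $g\in\Pi_s$ with
\[|\psi(\log g)|\geq|p|^{s+c+2}.\]
\end{lem}

\begin{proof}
Let $L$ be as in \ref{Gauss}, and let $\eta\in V(L)$ be the image of the Gauss point. The chosen point of $V_\infty$, with a choice of roots of the coordinates, gives a point $\tilde\eta\in\widetilde{W}(\widehat{\overline{L}})$. For $\tau\in G_L$, write $\tau\tilde\eta=\tilde\eta\cdot(g_\tau,\gamma_\tau)$. Then $g_\tau\in\Pi_s$.

We have $T_i(\eta)=T_i(x)\exp z$, and the other coordinates of $\eta$ lie in $C'$. So the only nonzero component of $\gamma_\tau$ is the $i$-th, which equals $\kappa(\tau):=\kappa_{\exp z}(\tau)$. Since $\exp z$ is a $p^{s-2}$-th power in $L$, we have $\kappa(\tau)\in p^{s-2}\Z_p$. Write $M$ and $\theta$ for the values of $M$ and $\theta_i$ at $\tilde\eta$. Then $\theta\in \Mat_N(L)$, and \eqref{period} becomes
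\begin{equation} \label{galois}
\tau M=g_\tau^{-1}\,M\exp(\kappa(\tau)\theta).
\end{equation}

Below, $O(p^a)$ denotes a quantity of absolute value at most a constant times $|p|^a$, with a constant independent of $C'$, $x$, $s$, $\tilde\eta$, $\tau$ and $\psi\in\mathfrak{u}^*$. As $\widetilde{W}$ is quasi-compact, $M$, $M^{-1}$ and $\theta$ are $O(1)$.

Put $a=\lceil 9s/10\rceil$. By Lemma \ref{upper} we have $g_\tau=1+O(p^a)$, so \eqref{galois} gives $\tau M-M=O(p^a)$. By Ax's lemma there is $M_0\in \Mat_N(L)$ with $M-M_0=O(p^a)$. For large $s$ it is invertible, with inverse $O(1)$. Write
\[M=(1+P)M_0,\qquad \Theta'=M_0\theta M_0^{-1}\in \Mat_N(L).\]
Then $P=O(p^a)$ and $\Theta'=\Theta_i(\tilde\eta)+O(p^a)$. Equation \eqref{galois} now reads
\[g_\tau(1+\tau P)=(1+P)\exp(\kappa(\tau)\Theta').\]
Each of the four factors is $1+O(p^a)$. Comparing the terms of first order gives
\[\log g_\tau=\kappa(\tau)\Theta'-(\tau P-P)+O(p^{2a}).\]

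The form $\psi$ is defined over $\Q_p$, so it commutes with $\tau$. Putting $f=\psi(\Theta')\in L$ and $y=\psi(P)$, we get
\[\psi(\log g_\tau)=f\kappa(\tau)-(\tau y-y)+O(p^{2a}).\]
By \eqref{noncrit}, $|f|\geq|p|^c$ for large $s$. Lemma \ref{Tate} gives a $\tau$ with $|f\kappa(\tau)-(\tau y-y)|\geq|p|^{s+c+2}$. Since $2a\geq 9s/5$, the error term is strictly smaller for large $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{phase}]
Put
\[s'=\lceil 3k/4\rceil,\qquad s=k-c-2,\qquad h=k+1-j.\]
Take $k$ so large that Lemma \ref{upper} applies to $s'$, that Lemma \ref{lower} applies to $s$, and that $2(s-s')\geq h+3$. The last condition holds for large $k$, since its two sides are $k/2$ and $k/3$ up to bounded errors. None of these conditions involves $\ell$.

Fix $x\in V(C')$. As $9s'/10\geq j$, the monodromy over $\B(s')$ lies in $K_j$. So on $\B(s')$ the sheaf $\Phi_x^*\cL_\sigma$ is a direct sum of rank one local systems $\cK_\psi$, given by the characters $\chi_\psi$ in $\sigma|_{U_j}$. Here we take the base point above the Gauss point of $\B(s)$.

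Each $\cK_\psi$ comes from a $\Z/p^h$-torsor. By Lemma \ref{Kummer}(2), its restriction to $\B(s)$ has the form considered in Lemma \ref{acyclic}. By Lemma \ref{lower}, some $g\in\Pi_s$ has $\psi(\log g)\notin p^{k+1}\Z_p$, so this restriction is nontrivial. Therefore
\[H^*(\B(s),\Phi_x^*\cL_\sigma)=0.\]

Now consider $V\times\B(s)$ over $C$. Since $x$ was arbitrary, \ref{etale}(3) gives $R\pr_{1*}\Phi^*\cL_\sigma=0$. It also gives $R\pr_{1*}\pr_1^*\cL_\sigma=\cL_\sigma$. Because $\Phi$ is a group action, $(\Phi,\pr_2)$ is an automorphism of $V\times\B(s)$, and it pulls $\pr_1^*\cL_\sigma$ back to $\Phi^*\cL_\sigma$. Hence
\[H^*(V,\cL_\sigma)=H^*(V\times\B(s),\pr_1^*\cL_\sigma)\cong H^*(V\times\B(s),\Phi^*\cL_\sigma)=0.\qedhere\]
\end{proof}

\subsection{Finite covers of Shimura varieties}

\begin{para}
It remains to bound the contribution of the region where \eqref{noncrit} fails for every $i$. This region can be covered by few affinoids.
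\end{para}

\begin{lem} \label{cover}
Let $\psi_0\in\mathfrak{u}^*$ be primitive. There are integers $k'\geq 1$ and $c\geq 0$, and a finite cover of $Y_{k'}$ by affinoid opens
\[A_0,\dots,A_b,\qquad V_1,\dots,V_t,\]
such that the following holds. Each $V_\alpha$ lies over a chart, and there is an index $i$, depending on $\alpha$, for which \eqref{noncrit} holds on $V_{\alpha,\infty}$ for all $\psi\in\psi_0+p^{k'}\mathfrak{u}^*$.
\end{lem}

\begin{proof}
The projective variety $\iota(\Fl^{\psi_0})$ has dimension at most $b$. Its closure in $\bP^q_{\cO_C}$ is flat, so the special fibre has the same Hilbert function, and also has dimension at most $b$. Choose nonzero linear forms $f_0,\dots,f_b$ over $\Fbar_p$ with no common zero on this special fibre. Apply Theorem \ref{HT} to them and pull back along the finite map $Y_k\to S_k$. We obtain affinoids $A_0,\dots,A_b$ at a finite level, whose preimages in $Y_\infty$ contain every point lying over $\Fl^{\psi_0}$.

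The complement of these preimages is closed in $Y_\infty$, hence quasi-compact. By Theorem \ref{Sen}, at each of its points some function $\psi_0(\Theta_i)$ on some chart is nonzero. So, for a suitable $c$, the complement is covered by the finitely many quasi-compact opens $\{|\psi_0(\Theta_i)|\geq|p|^c\}$, as the chart and $i$ vary. Since $|Y_\infty|=\varprojlim_k|Y_k|$, each of these is the preimage of a quasi-compact open at a finite level. We write the latter as a finite union of affinoids $V_\alpha$.

Finally, the $\Theta_i$ are bounded. So for large $k'$ we have $|(\psi-\psi_0)(\Theta_i)|\leq|p|^{c+1}$ whenever $\psi\equiv\psi_0\bmod p^{k'}$. Enlarge $k'$ if necessary, and pull all the affinoids back to $Y_{k'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
The set of primitive elements of $\mathfrak{u}^*$ is compact. So it is covered by finitely many of the sets $\psi_0+p^{k'}\mathfrak{u}^*$ of Lemma \ref{cover}. Let $k_0$ be the largest of the integers $k'$ which occur, and pull the corresponding covers back to $Y_{k_0}$.

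As $Y_{k_0}$ is separated, any intersection of members of one of these covers is affinoid. Proposition \ref{phase} applies to each of the finitely many intersections which involve some $V_\alpha$. Choose $k_1\geq 6k_0$ which works for all of them.

Let $\sigma$ be an irreducible smooth $\Fbar_\ell$-representation of $U_{k_0}$ which is nontrivial on $U_{k_1}$. Let $k\geq k_1$ be the largest integer such that $\sigma$ is nontrivial on $U_k$. Then $\sigma|_{U_j}$ contains a character $\chi_\psi$ with $\psi$ primitive. By Clifford's theorem, it is a direct sum of characters $\chi_{\psi\circ\Ad(g)}$ with $g\in U_{k_0}$. All the forms $\psi\circ\Ad(g)$ are congruent to $\psi$ modulo $p^{k_0}$, so they lie in a single one of our sets $\psi_0+p^{k'}\mathfrak{u}^*$.

Use the corresponding cover, and consider its alternating \v{C}ech spectral sequence for $\cL_\sigma$. An intersection which involves some $V_\alpha$ has no cohomology, by Proposition \ref{phase}. Any other intersection involves at most $b+1$ members, and has no cohomology above degree $d$ by \ref{etale}(1). Therefore
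\[H^i(Y_{k_0},\cL_\sigma)=0\qquad\text{for } i>d+b.\]
The dual of $\sigma$ satisfies the same hypothesis. Poincar\'e duality on the compact complex manifold $Y_{k_0}$ then gives the vanishing for $i<d-b$.

Now let $\sigma$ be as in the theorem. Its restriction to the pro-$p$ group $U_{k_0}$ is a direct sum of irreducible representations of the kind just treated. The cover $Y_{k_0}\to Y$ has $p$-power degree, so $H^i(Y,\cL_\sigma)$ is a direct summand of $H^i(Y_{k_0},\cL_\sigma)$.
\end{proof}

\subsection{The case of ball quotients} \label{ball}

\begin{para}
We return to the notation of the introduction. Let $\rmG$ be the $\Q$-group of elements $g\in B^\times$ with $gg^*\in\mathbb{G}_m$. It is part of a Shimura datum of PEL type \cite[\S\S 4--5]{Kot92}, hence of Hodge type. Its derived group is $\mathrm{Res}_{F/\Q}\rmG_1$, and its connected symmetric domain is the $d$-ball. The group $\rmG_1$ is anisotropic. Indeed, otherwise its real rank at $\tau_0$ would be at least the index of $B$, which is at least $2$.

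Choose $\bC\cong C$ so that $\tau_0:F\to\bC\cong C$ induces the place $v$. In \ref{setup}, take
\[\mathfrak{h}=\Lie \rmG_1(F_v)=\mathfrak{sl}_m(D),\]
and let $\mathfrak{h}'$ be its centralizer in $\mathfrak{g}$. Then the $U_k$ are compact open subgroups of $\rmG_1(F_v)$.
\end{para}

\begin{lem} \label{eigen}
We have $b\leq d-r$.
\end{lem}

\begin{proof}
A nonzero $\Q_p$-linear form on $\mathfrak{h}$ can be written as $\psi(X)=\mathrm{Tr}_{F_v/\Q_p}\mathrm{Trd}(\xi X)$, with $0\neq\xi\in\mathfrak{sl}_m(D)$. The Lie algebra $\mathfrak{h}\otimes_{\Q_p}C$ is a product of copies of $\mathfrak{sl}_n(C)$ indexed by the embeddings $F_v\to C$, and $\mathfrak{n}_x$ lies in the factor indexed by $\tau_0$. The variety $\Fl$ is the space of lines, or of hyperplanes, in $C^n$. The orthogonal of $\mathfrak{n}_x$ for the trace form is the stabilizer of $x$. So $\Fl^\psi$ is the union of the projective spaces of the eigenspaces of the matrix $\tau_0(\xi)$, or of its transpose. We must show that an eigenspace has dimension at most $n-r$.

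Let $\lambda$ be an eigenvalue, and let $f$ be its degree over $F_v$. Suppose that $f=1$. Then $\xi-\lambda$ is a non-invertible element of $\Mat_m(D)$. It is nonzero because $\xi$ is not central. Hence $m\geq 2$, and $\xi-\lambda$ has rank at least $e$ over $C$. The eigenspace has dimension at most $n-e$.

Suppose that $f\geq 2$. The characteristic polynomial has coefficients in $F_v$, so the eigenspace has dimension at most $n/f$. If $m\geq 2$, then $n/f\leq n/2\leq n-e$. If $m=1$, then $F_v[\xi]$ is a subfield of $D$ of degree $f$. So $f$ divides $n$, and $n/f\leq n/n_0$.
\end{proof}

\begin{para}
By strong approximation, the closure of $\Gamma$ in $\rmG_1(F_v)$ is open. Shrink $\mathfrak{u}$ so that this closure contains $U_0$. Then $\Gamma_0=\Gamma(U_0)$ is dense in $U_0$. It is torsion-free, so it is the fundamental group of a closed oriented aspherical manifold of dimension $2d$.
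\end{para}

\begin{prop} \label{lattice}
Let $\Gamma'\subseteq\Gamma_0$ be a normal subgroup of finite index. There is an open normal subgroup $U_*\subseteq U_0$ with the following property. Let $\ell\neq p$. Let $\sigma$ be a smooth representation of $U_0$ with $\sigma^{U_*}=0$, and $\bar\rho$ a representation of $\Gamma_0/\Gamma'$, both finite-dimensional over $\Fbar_\ell$. Then
\[H^i(\Gamma_0,\sigma\otimes\bar\rho)=0\qquad\text{for } i\notin[r,2d-r].\]
\end{prop}

\begin{proof}
We may shrink $\Gamma'$, and so assume that it lies in $K^pK_0$. The quotient $Y$ of the ball by $\Gamma'$ is then a finite covering of a component of $S_0$. By the Riemann existence theorem it is finite \'etale over $S_0$. The local system $\cL_\sigma$ on $Y$ corresponds to $\sigma|_{\Gamma'}$.

Take $U_*=U_{k_1}$, with $k_1$ as in Theorem \ref{general}. By Lemma \ref{eigen}, $H^i(\Gamma',\sigma\otimes\bar\rho)=0$ for $i<r$. The Hochschild--Serre spectral sequence gives the same vanishing for $\Gamma_0$. Applying this to the duals of $\sigma$ and $\bar\rho$, and using Poincar\'e duality for $\Gamma_0$, gives the vanishing for $i>2d-r$.
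\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
Take $U_*$ as in Proposition \ref{lattice}, and let $U\subseteq U_*$ be an open subgroup. Averaging over the normal pro-$p$ subgroup $U_*$ gives a decomposition of $U_0$-modules
\[\Z[1/p][U_0/U]=\Z[1/p][U_0/U_*]\oplus N_U.\]
The module $N_U$ is free of finite rank over $\Z[1/p]$, and $N_U\otimes\Fbar_\ell$ has no nonzero $U_*$-fixed vector. Since $\Gamma_0$ is dense in $U_0$, Shapiro's lemma shows that restriction extends to an isomorphism
\begin{equation} \label{new}
R\Gamma(\Gamma(U),A)\cong R\Gamma(\Gamma(U_*),A)\oplus R\Gamma(\Gamma_0,N_U\otimes A).
\end{equation}
This holds for every $\Z[1/p][\Gamma_0]$-module $A$.

The complex $Q_U=R\Gamma(\Gamma_0,N_U)$ is perfect over the principal ideal domain $\Z[1/p]$. By Proposition \ref{lattice}, $Q_U\otimes^{\mathbb{L}}\mathbb{F}_\ell$ has cohomology only in degrees $[r,2d-r]$, for every $\ell\neq p$. So $Q_U$ is quasi-isomorphic to a complex of finite free modules placed in these degrees. When $\Gamma_0$ acts trivially on $A$, the last term of \eqref{new} is $Q_U\otimes^{\mathbb{L}}A$. It therefore has no cohomology outside $[r,2d-r]$.
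\end{proof}

\section{Applications}

\subsection{Betti numbers and torsion}

\begin{proof}[Proof of Corollary \ref{introcor}]
The first part holds because $r\geq 2$. If $n$ is prime, then $r=d$, so the complex $Q_U$ is a free module placed in degree $d$. By \eqref{new},
\[H^*(\Gamma(U),\Z[1/p])\cong H^*(\Gamma(U_*),\Z[1/p])\oplus\Z[1/p]^{a_U},\]
with the second summand in degree $d$. Comparing Euler characteristics gives
\[a_U=(-1)^d\big(\chi(\Gamma(U))-\chi(\Gamma(U_*))\big).\]
The same decomposition holds over any field of characteristic different from $p$. This proves the second part.
\end{proof}

\begin{rem}
Let $n$ be prime, and suppose that $\rmG_1$ has any signature $(a,n-a)$ at $\tau_0$, with $0<a<n$. Then $\Fl$ is a Grassmannian. A nonzero $\xi\in\mathfrak{sl}_1(D)$ has $n$ distinct eigenvalues, so it preserves only finitely many subspaces, and $b=0$. Hence Corollary \ref{introcor}(2) holds in this case as well, with $d=a(n-a)$ and the same proof.
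\end{rem}

\begin{rem}
One has to invert $p$ in Theorem \ref{MT}. The nonzero classes in $H^1(\Gamma(U_k),\mathbb{F}_p)$ which come from $U_k/U_{k+1}$ vanish on $\Gamma(U_{k+1})$.

One also needs the hypothesis $B\not\cong \Mat_n(E)$. For cocompact lattices with $B=\Mat_n(E)$, there are congruence subgroups $\Gamma$ with $b_1(\Gamma)>0$; see \cite{Kaz77} and \cite[Chapter VIII]{BW00}. This cohomology comes from a nontrivial automorphic representation. At every finite place $v$ the group $\rmG_1(F_v)$ is noncompact, so by strong approximation the local component is infinite-dimensional. Thus $b_1(\Gamma(U))$ is unbounded along every $v$-adic tower.
\end{rem}

\subsection{Coefficients in a linear representation}

\begin{para}
Because Proposition \ref{lattice} allows any subgroup $\Gamma'$, it also controls cohomology with coefficients in representations which need not come from the algebraic group.
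\end{para}

\begin{cor} \label{coeff}
Let $\rho$ be a finite-dimensional representation of $\Gamma$ over a field of characteristic different from $p$. There is a compact open subgroup $U_*\subseteq\rmG_1(F_v)$, depending on $\rho$, such that
\[H^i(\Gamma(U_*),\rho)\longrightarrow H^i(\Gamma(U),\rho)\]
is an isomorphism for all open subgroups $U\subseteq U_*$ and all $i\notin[r,2d-r]$.
\end{cor}

\begin{proof}
The group $\Gamma$ is finitely generated. So $\rho$ comes from a representation $\rho_R$ on a free module over a finitely generated subring $R$ of the field, with $1/p\in R$. Choose a maximal ideal $\mathfrak{m}$ of $R$. Its residue field is finite, of some characteristic $\ell\neq p$. Let $\Gamma'$ be the kernel of the action of $\Gamma_0$ on $\rho_R/\mathfrak{m}$, and take $U_*$ as in Proposition \ref{lattice}.

The complex $R\Gamma(\Gamma_0,N_U\otimes\rho_R)$ is perfect over the domain $R$. Its fibre at $\mathfrak{m}$ has no cohomology outside $[r,2d-r]$. By semicontinuity, the same is true of its generic fibre. Now apply \eqref{new} with $A=\rho$.
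\end{proof}

\begin{thebibliography}{BLLS14}

\bibitem[Ax70]{Ax70} J. Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970).

\bibitem[Ber93]{Ber93} V. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[BLLS14]{BLLS14} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. \textbf{8} (2014).

\bibitem[BM21]{BM21} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. \textbf{170} (2021).

\bibitem[BW00]{BW00} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[CE09]{CE09} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. \textbf{170} (2009).

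\bibitem[Clo93]{Clo93} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. \textbf{72} (1993).

\bibitem[CS17]{CS17} A. Caraiani and P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[GL87]{GL87} M. Green and R. Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987).

\bibitem[Hub96]{Hub96} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[Kap13]{Kap13} M. Kapovich, \emph{Noncoherence of arithmetic hyperbolic lattices}, Geom. Topol. \textbf{17} (2013).

\bibitem[Kaz77]{Kaz77} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977).

\bibitem[Kot92]{Kot92} R. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. \textbf{5} (1992).

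\bibitem[Lep13]{Lep13} E. Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. Res. Inst. Math. Sci. \textbf{49} (2013).

\bibitem[LP26]{LP26} K.-W. Lan and L. Pan, \emph{Some vanishing results for the rational completed cohomology of Shimura varieties}, arXiv:2603.27932.

\bibitem[LZ17]{LZ17} R. Liu and X. Zhu, \emph{Rigidity and a Riemann--Hilbert correspondence for $p$-adic local systems}, Invent. Math. \textbf{207} (2017).

\bibitem[Pan22]{Pan22} L. Pan, \emph{On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi \textbf{10} (2022).

\bibitem[RCa]{RCa} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[RCb]{RCb} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.

\bibitem[Rog90]{Rog90} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies \textbf{123}, Princeton Univ. Press, 1990.

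\bibitem[Sch13a]{Sch13a} P. Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013); corrigendum, ibid. \textbf{4} (2016).

\bibitem[Sch13b]{Sch13b} P. Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, Int. Press, 2013.

\bibitem[Sch15]{Sch15} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. \textbf{182} (2015). Numbering as in arXiv:1306.2070.

\bibitem[SX91]{SX91} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. \textbf{64} (1991).

\bibitem[Was78]{Was78} L. Washington, \emph{The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension}, Invent. Math. \textbf{49} (1978).

\end{thebibliography}

\end{document}
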